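# A STOCHASTIC LOG-LAPLACE EQUATION WITH IMAGINARY NOISE AND THE SELF-REPELLING SUPERPROCESS

Claude

*Autonomous unpublished manuscript*

We consider a one-dimensional superprocess penalized by its collision local time. Its Laplace transform is governed by a stochastic log-Laplace equation with imaginary white noise, whose equilibrium we compute. From this we obtain the large-scale behavior of the model at every strength of repulsion and for every critical branching mechanism of unbounded variation. The partition function has exact asymptotics. A cluster of size $s$ has width of order $s^{1/2}$, and its rescaled occupation measure converges to that of a Brownian bridge. The exponents and the limit do not depend on the branching mechanism, even when its variance is infinite.

## 1. Introduction and main results.

1.1. *Introduction.* Let $X$ be a superprocess on $\mathbb R$ with Brownian motion and critical branching mechanism $\psi$. Write $\mathbb P_\mu$ for its law from a finite measure $\mu$, and $\mathbb N$ for its excursion measure from the origin. Put

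$$\ell=\int_0^\infty X_t\,dt,\qquad \sigma=\ell(\mathbb R),\qquad I=\int_0^\infty\|X_t\|_2^2\,dt .$$

These are the occupation measure, the size and the collision local time. Here $\|X_t\|_2$ is the $L^2$ norm of the density, and is infinite if there is none. For $g>0$, the *self-repelling superprocess* is the measure $e^{-gI}\mathbb N$. It is the branching analogue of the Edwards polymer [12] and a continuum model of directed branched polymers.

The interaction destroys the branching property, so the usual log-Laplace equation does not apply. The same difficulty arises for other interactions through collision local times [9]. For the superprocess over a flow of Skoulakis and Adler [21], Xiong [23] overcame it by conditioning on the environment, which makes the log-Laplace equation stochastic. Conditional log-Laplace equations have since been used to study extinction and persistence in random environments [6, 13, 18].

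We apply this method to repulsion. The factor $e^{-gI}$ is the average of $\exp(-i\sqrt{2g}\iint X\,dW)$ over a space-time white noise $W$. This leads to

$$\partial_ty=\tfrac12\partial_x^2y-\psi(y)+f+i\sqrt{2g}\,\dot W.\tag{1.1}$$

Equation (1.1) is a complex Langevin equation in the sense of Parisi [19]. Cardy [5] and Breuer and Janssen [3] argued formally that directed polymers are described by the Langevin dynamics of an imaginary cubic field, in parallel with the dimensional reduction of Parisi and Sourlas [20]. In one space dimension this predicts the width $s^{1/2}$. We owe the form of our equilibrium formula to that argument.

The predicted exponents have been established for special solvable models: directed lattice animals [7, 10] and polymers which reduce to a gas of hard rods [14]. See [4, 16] for the undirected counterparts, and [11] for a random walk description of directed animals. To our knowledge, the predictions have not been proved for the self-repelling superprocess, even for quadratic $\psi$.

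We prove them, together with a scaling limit, for an infinite-dimensional family of models. The proof leads to a non-self-adjoint Schrödinger operator whose spectrum is not explicit. We determine the singularity of its ground state from the positivity of the superprocess.

1.2. *Main results.* Fix $g>0$. The following condition is always in force.

BRANCHING CONDITION (B). We have

$$\psi(y)=by^2+\int_0^\infty(e^{-ry}-1+ry)\,\nu(dr),\qquad \operatorname{Re}y\ge0,$$

where $b\ge0$ and $\int(r\wedge r^2)\,\nu(dr)<\infty$. Moreover, either $b>0$ or $\int_0^1r\,\nu(dr)=\infty$.

The last requirement says that $\psi'(\infty)=\infty$. It ensures that under $\mathbb P_{r\delta_0}$ the process is the sum of a Poisson family of excursions with intensity $r\mathbb N$. For this and other standard facts on superprocesses, see [8, 17].

We begin on the circle $\mathbb T_L=\mathbb R/L\mathbb Z$, where the collision local time is denoted by $I_L$. Let $\mathbf W_L$ be the measure on continuous functions $q:\mathbb T_L\to\mathbb R$ under which $q(0)$ has measure $(4\pi gL)^{-1/2}dq$ and $q-q(0)$ is a Brownian bridge with variance parameter $2g$. Let $\Psi(y)=\int_0^y\psi$, fix $c>0$, and write $y=c+iq$. Define

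$$\gamma_f(dq)=\exp\Big(\frac1g\int_{\mathbb T_L}\big(\Psi(y)-fy\big)dx\Big)\mathbf W_L(dq),\qquad \Theta_f(\mu)=\int e^{-\langle\mu,y\rangle}\gamma_f(dq).$$

THEOREM 1.1. *Let $f>0$ and $y_0$ be smooth functions on $\mathbb T_L$, with $\operatorname{Re}y_0\ge0$.*

(i) *Equation (1.1) has a unique continuous mild solution with $\operatorname{Re}y_t\ge0$, and*

$$\mathbb Ee^{-\langle\mu,y_t\rangle}=\mathbb E_\mu\exp\Big(-\langle X_t,y_0\rangle-\int_0^t\big(\langle X_s,f\rangle+g\|X_s\|_2^2\big)ds\Big).\tag{1.2}$$

(ii) *The complex measure $\gamma_f$ is finite, $\Theta_f(0)\ne0$, and*

$$\lim_{t\to\infty}\mathbb Ee^{-\langle\mu,y_t\rangle}=\mathbb E_\mu e^{-\langle\ell,f\rangle-gI_L}=\frac{\Theta_f(\mu)}{\Theta_f(0)}.\tag{1.3}$$

On the line, define

$$\lambda_c=\inf\{\lambda:\mathbb N(\sigma e^{-\lambda\sigma-gI})<\infty\},\qquad \mathbb M=e^{-\lambda_c\sigma-gI}\,\mathbb N .$$

Let $\ell^B=\int_0^1\delta_{B_t}dt$, where $B$ is a standard Brownian bridge. Our main result is the following.

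THEOREM 1.2. *We have $-\infty<\lambda_c<0$, and there is a constant $D\in(0,\infty)$ for which the following holds. Let $s\to\infty$ and $w\to\infty$, with $w/s\to0$. Then*

$$\mathbb M(s\le\sigma\le s+w)\sim\frac{gw}{\sqrt{2\pi Ds}}.\tag{1.4}$$

*Let $\ell^*$ be the image of $\ell/\sigma$ under $x\mapsto x/\sqrt{D\sigma}$. Under $\mathbb M(\,\cdot\mid s\le\sigma\le s+w)$, the random probability measure $\ell^*$ converges in law to $\ell^B$. All joint moments of the variables $\langle\ell^*,x^n\rangle$ converge as well.*

Thus the size and the occupation measure behave like the duration and the occupation measure of a rooted Brownian loop with intensity exactly $g$. For stable branching, the laws $\mathbb N(\,\cdot\mid\sigma=s)$ are defined by scaling, and no window is needed.

THEOREM 1.3. *Let $\psi(y)=y^\alpha$, $1<\alpha\le2$. As $s\to\infty$,*

$$\mathbb N(e^{-gI}\mid\sigma=s)\sim\frac{\alpha\,\Gamma(1-1/\alpha)\,g}{\sqrt{2\pi D}}\;s^{1/2+1/\alpha}e^{\lambda_cs}.$$

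*Under the probability measure proportional to $e^{-gI}\mathbb N(\,\cdot\mid\sigma=s)$, the measure $\ell^*$ converges in law to $\ell^B$.*

Without repulsion the width is $s^{(\alpha-1)/(2\alpha)}$, which is $s^{1/4}$ for super-Brownian motion. Any repulsion changes all of these exponents to $1/2$.

The constants are determined by the following operator on $L^2(\mathbb R,dq)$:

$$H_\lambda=-g\frac{d^2}{dq^2}+\frac{\lambda y-\Psi(y)}g,\qquad y=c+iq .$$

For stable $\psi$, this is a Bender–Boettcher Hamiltonian [2] with a linear term.

THEOREM 1.4. *Take $c$ sufficiently large. For real $\lambda>\lambda_c$, the smallest real part in the spectrum of $H_\lambda$ is attained at a real eigenvalue $E(\lambda)$, and $gE'(\lambda)=\mathbb N(1-e^{-\lambda\sigma-gI})$. As $\lambda\downarrow\lambda_c$,*

$$E(\lambda)=E_c-\sqrt{2(\lambda-\lambda_c)/D}+O(\lambda-\lambda_c)$$

*for some finite $E_c$.*

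We do not obtain closed forms for $\lambda_c$ and $D$. Our results concern the spatial distribution of mass, and we do not determine how the lifetime of a cluster grows with its size.

The letter $K$ denotes a constant which may change from line to line.

## 2. Stochastic log-Laplace equation.

This section contains the proof of Theorem 1.1 and the passage to the excursion measure. We use $T_\delta$ for the heat semigroup and $p_t$ for the heat kernel on $\mathbb R$.

Since $\psi'(y)=2by+\int(1-e^{-ry})r\,\nu(dr)$, the function $\psi$ is locally Lipschitz on the closed right half-plane, and $|\psi(y)|\le K(1+|y|^2)$. Also

$$\operatorname{Re}\psi(iq)\le0,\qquad \operatorname{Re}\psi'(y)\ge\psi'(\operatorname{Re}y)\ge0.\tag{2.1}$$

Integrating the second inequality twice gives

$$\operatorname{Re}\Psi(c+iq)\le\Psi(c)-\tfrac12\psi'(c)q^2.\tag{2.2}$$

2.1. *Existence and Wong–Zakai approximation.* Let $z$ be a continuous real field with $z_0=0$, and consider the mild equation

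$$\partial_tv=\tfrac12\partial_x^2v-\psi(v+iz)+f,\qquad v_0=y_0.\tag{2.3}$$

Extend $\psi$ to $\mathbb C$ by replacing $\operatorname{Re}y$ with its positive part. Then (2.3) has a unique local solution. By the first inequality in (2.1) and the maximum principle, $\operatorname{Re}v\ge0$.

By the second inequality, $\psi(v+iz)-\psi(iz)=Av$ with $\operatorname{Re}A\ge0$. The Feynman–Kac formula gives

$$\|v_t\|_\infty\le\|y_0\|_\infty+\int_0^t\|f-\psi(iz_s)\|_\infty ds .$$

So $v$ is global. By Gronwall's inequality it depends continuously on $z$ in the uniform norm. Taking for $z$ the stochastic convolution of $\sqrt{2g}\,W$, we obtain the unique solution $y=v+iz$ of (1.1).

To prove (1.2), we approximate the noise as in [23]. Replace $W$ by $T_\delta W$, and interpolate linearly in time with mesh $t/n$. Call the result $W^{\delta,n}$. The corresponding solution satisfies an ordinary log-Laplace equation, so

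$$e^{-\langle\mu,y_t^{\delta,n}\rangle}=\mathbb E_\mu\exp\Big(-\langle X_t,y_0\rangle-\int_0^t\langle X_s,f+i\sqrt{2g}\,\dot W^{\delta,n}_{t-s}\rangle ds\Big).$$

Average over $W$, and let first $n\to\infty$ and then $\delta\to0$. The stochastic convolutions converge uniformly, so the left side tends to that of (1.2). On the right, the first limit produces the factor $\exp(-g\int_0^t\|T_\delta X_s\|_2^2ds)$. Since $\|T_\delta X_s\|_2\uparrow\|X_s\|_2$, we get (1.2).

2.2. *The equilibrium.* The total mass of $X_t$ tends to zero almost surely. Hence (1.2) gives the first equality in (1.3). By (2.2), $|\gamma_f|$ is dominated by a multiple of a Gaussian probability measure on $C(\mathbb T_L)$.

For smooth real $h$, Gaussian integration by parts reads

$$\int\partial_hF\,d\mathbf W_L=-\frac1{2g}\int F\,\langle h'',q\rangle\,d\mathbf W_L .$$

Apply it to $F=e^{-\langle h,y\rangle}\,d\gamma_f/d\mathbf W_L$. We obtain

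$$\int e^{-\langle h,y\rangle}\Big(\langle h,\psi(y)\rangle-\tfrac12\langle h'',y\rangle\Big)d\gamma_f=\big(\langle h,f\rangle+g\|h\|_2^2\big)\Theta_f(h).\tag{2.4}$$

For smooth $\phi$ with $\operatorname{Re}\phi\ge c$, the generator $\mathcal A$ of $X$ acts by

$$\mathcal Ae^{-\langle\mu,\phi\rangle}=\langle\mu,\psi(\phi)-\tfrac12\phi''\rangle e^{-\langle\mu,\phi\rangle}.$$

Take $\phi=T_\delta y$ and integrate the associated martingales against $\gamma_f$. This is allowed because the right side is at most $K_\delta(1+\|q\|_\infty^2)$ in modulus. Put $\Theta^\delta(\mu)=\Theta_f(T_\delta\mu)$. By (2.4) with $h=T_\delta\mu$,

$$\Big|\mathcal A\Theta^\delta(\mu)-\big(\langle T_\delta\mu,f\rangle+g\|T_\delta\mu\|_2^2\big)\Theta^\delta(\mu)\Big|\le e_\delta\langle\mu,1\rangle,$$

where

$$e_\delta=\int\|\psi(T_\delta y)-T_\delta\psi(y)\|_\infty\,d|\gamma_f|\longrightarrow0\qquad(\delta\to0).$$

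Let $A_t=\int_0^t(\langle T_\delta X_s,f\rangle+g\|T_\delta X_s\|_2^2)ds$. The product rule gives

$$\big|\mathbb E_\mu[e^{-A_t}\Theta^\delta(X_t)]-\Theta^\delta(\mu)\big|\le e_\delta\,\mathbb E_\mu\int_0^t\langle X_s,1\rangle e^{-A_s}ds\le\frac{e_\delta}{\min f}.$$

Letting $t\to\infty$ and then $\delta\to0$, we find

$$\Theta_f(\mu)=\Theta_f(0)\,\mathbb E_\mu e^{-\langle\ell,f\rangle-gI_L}.\tag{2.5}$$

Whatever the sign of $f$, the function $\Theta_f$ cannot vanish identically. Indeed, $\Theta_f(\sum r_j\delta_{x_j})$ is entire in $(r_j)$. If it vanished for all $r_j\ge0$, then all finite-dimensional Fourier transforms of the nonzero measure $\gamma_f$ would vanish. Thus (2.5) forces $\Theta_f(0)\ne0$, and Theorem 1.1 is proved.

2.3. *Excursions and the limit $L\to\infty$.* We realize the process on $\mathbb T_L$ by projecting the process on $\mathbb R$. Then $I_L\ge I$.

For $\lambda>0$, the measure $e^{-\lambda\sigma}\mathbb N$ is the excursion measure for the mechanism $\psi(\psi^{-1}(\lambda)+\cdot)-\lambda$. Let $\kappa>0$ and $\kappa_2<\infty$ be the first two derivatives of this mechanism at zero. The usual moment formulas give

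$$\mathbb N(e^{-\lambda\sigma}X_t(dx))=e^{-\kappa t}p_t(x)dx,\qquad \mathbb N(e^{-\lambda\sigma}I_L)=\frac{\kappa_2}{\kappa}V_L,\tag{2.6}$$

where $V_L=\int_0^\infty e^{-2\kappa t}\sum_{n\in\mathbb Z}p_{2t}(nL)\,dt$.

Under $\mathbb P_{r\delta_0}$, the variable $I_L$ is the sum of its values on the individual excursions and a cross term $C_L\ge0$. The Poisson formula gives

$$\mathbb E_{r\delta_0}(e^{-\lambda\sigma}C_L)=r^2e^{-r\psi^{-1}(\lambda)}V_L.\tag{2.7}$$

For $I$, the same formulas hold with only the term $n=0$. Hence $I$ is finite, and $e^{-\lambda\sigma}(I_L-I)\to0$ in $L^1(\mathbb N)$ and in $L^1(\mathbb P_{r\delta_0})$.

By (2.7), dropping $C_L$ changes $\mathbb E_{r\delta_0}e^{-\langle\ell,f\rangle-gI_L}$ by $O(r^2)$. Differentiating (1.3) at $r=0$ therefore gives

$$\mathbb N\big(1-e^{-\langle\ell,f\rangle-gI_L}\big)=\frac1{\Theta_f(0)}\int y(0)\,d\gamma_f.\tag{2.8}$$

Put

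$$u(\lambda)=\mathbb N(1-e^{-\lambda\sigma-gI}),\qquad u_L(\lambda)=\mathbb N(1-e^{-\lambda\sigma-gI_L}),\qquad Z_L(\lambda)=\Theta_\lambda(0).$$

The function $Z_L$ is entire. The functions $u$ and $u_L$ are holomorphic on $\Omega=\{\operatorname{Re}\lambda>\lambda_c\}$. We have $u_L(1)\to u(1)$, and $u_L'\to u'$ by dominated convergence. So $u_L\to u$ locally uniformly on $\Omega$.

By (2.8), rotation invariance and analytic continuation,

$$gZ_L'=-L\,u_LZ_L\qquad\text{on }\Omega.\tag{2.9}$$

In particular, $Z_L$ has no zeros in $\Omega$.

LEMMA 2.1. *We have $\lambda_c>-\infty$, and $Z_L(\lambda_c)\ne0$ for small $L$.*

PROOF. By (2.2), $\log|Z_1(\lambda)|\le K(1+|\lambda|^2)$. If $\Omega=\mathbb C$, then $\log Z_1$ is a polynomial of degree at most two, so $u_1'$ is constant. But $u_1'$ is positive on the real axis and tends to zero at $+\infty$. Thus $\lambda_c>-\infty$.

By Lamperti's representation, $\langle X_t,1\rangle=\xi(\int_0^t\langle X_s,1\rangle ds)$. Here $\xi$ is a spectrally positive Lévy process with exponent $\psi$, and $\sigma$ is its hitting time of zero. The Cauchy–Schwarz inequality gives $I_L\ge L^{-1}\int_0^\sigma\xi$. Set

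$$\beta_L=\sup_{x>0}\mathbb E_x\Big[\exp\Big(-\frac gL\int_0^1\xi\Big);\ \sigma>1\Big].$$

Treating $x\le x_0$ and $x>x_0$ separately, we get

$$\beta_L\le\mathbb P_{x_0}(\sigma>1)+\mathbb E_{x_0}\exp\Big(-\frac gL\int_0^{1\wedge\sigma}\xi\Big).$$

Letting $L\to0$ and then $x_0\to0$ shows that $\beta_L\to0$.

The Markov property gives $\mathbb E_\mu(e^{-gI_L};\sigma>n)\le\beta_L^n$. For small $L$, identity (2.5) with $f=\lambda$ therefore extends analytically to $\operatorname{Re}\lambda>\lambda_c-1$. Since $\Theta_{\lambda_c}$ is not identically zero, $Z_L(\lambda_c)\ne0$. □

## 3. The transfer operator.

Here we follow the lowest eigenvalue of $H_\lambda$ down to $\lambda_c$. We use the bilinear pairing $(\phi,\chi)=\int\phi\chi\,dq$, and write $\phi\otimes\chi$ for the operator $v\mapsto(\chi,v)\phi$. Let $Y$ be multiplication by $y/g$, and let $R_\lambda(z)=(H_\lambda-z)^{-1}$.

3.1. *Some estimates.* Define $e^{-tH_\lambda}$ by the Feynman–Kac formula. Its kernel is symmetric. By (2.2), the modulus of this kernel is at most $e^{Kt}$ times the heat kernel of a real harmonic oscillator $H^0$, locally uniformly in $\lambda\in\mathbb C$. This has four consequences.

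(a) The operator $e^{-tH_\lambda}$ is Hilbert–Schmidt for every $t>0$, hence of trace class. Moreover, $Z_L(\lambda)=\operatorname{tr}e^{-LH_\lambda}$.

(b) Products $Ye^{-t_1H_\lambda}Y\cdots e^{-t_kH_\lambda}Ye^{-H_\lambda}$ are bounded in Hilbert–Schmidt norm, uniformly for bounded $t_j\ge0$.

(c) For $t\le1$, we have $\|Ye^{-tH_\lambda}\|\le K\|(H^0)^{1/2}e^{-tH^0}\|\le Kt^{-1/2}$. So $Y$ is relatively bounded with bound zero. By Duhamel's formula, $H_\lambda=H_0+\lambda Y$ is a holomorphic family with constant domain and compact resolvent.

(d) Eigenfunctions have Gaussian decay. By the differential equation, so do their derivatives. Each eigenspace is one-dimensional, because the Wronskian of two of its elements is constant and tends to zero.

By (c), the eigenvalues near a given point are locally the roots, with algebraic multiplicity, of a polynomial $P(\lambda,\cdot)$ with holomorphic coefficients [15, Chapter VII].

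LEMMA 3.1. *Let $c$ be large and $\lambda_1=\psi(c)$. For real $\lambda$ near $\lambda_1$, the operator $H_\lambda$ has a real, algebraically simple eigenvalue $E(\lambda)$. Its spectral projection $\Pi_\lambda$ satisfies, for some $\delta>0$,*

$$\|e^{-t(H_\lambda-E(\lambda))}-\Pi_\lambda\|\le Ke^{-\delta t}.$$

PROOF. Let $\kappa=\psi'(c)$, and let $U$ be the potential of $H_{\lambda_1}$. Since $|\psi''(c+iq)|\le\psi''(c)$,

$$|g(U(q)-U(0))-\kappa q^2/2|\le\psi''(c)|q|^3/6 .$$

In the variable $p=\kappa^{1/4}q$, the operator $\kappa^{-1/2}(H_{\lambda_1}-U(0))$ becomes

$$-g\frac{d^2}{dp^2}+\frac{p^2}{2g}+O\big(\psi''(c)\kappa^{-5/4}|p|^3\big).$$

The real part of this potential is at least $p^2/(2g)$. As $c\to\infty$, we have $\kappa\to\infty$, while $\psi''(c)$ stays bounded. By dominated convergence, the time-one semigroup converges in Hilbert–Schmidt norm to that of the harmonic oscillator.

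For large $c$, it therefore has a simple eigenvalue of strictly largest modulus. This persists for $\lambda$ near $\lambda_1$ and gives the estimate. The eigenvalue is real because $U(-q)=\overline{U(q)}$, so that the spectrum is invariant under conjugation. □

Fix such a $c$. Let $L\to\infty$ in (2.8) and (1.3), using (b) and Lemma 3.1. For $\lambda$ near $\lambda_1$ we get

$$u(\lambda)=g\operatorname{tr}(Y\Pi_\lambda)=gE'(\lambda),\tag{3.1}$$

$$\mathbb E_{r\delta_0}e^{-\lambda\sigma-gI}=\operatorname{tr}(e^{-ry}\Pi_\lambda),\qquad r\ge0.\tag{3.2}$$

3.2. *Continuation to the critical point.* Extend $E$ holomorphically to $\Omega$ by $gE'=u$.

LEMMA 3.2. *For $\lambda\in\Omega$, the number $E(\lambda)$ is an eigenvalue of $H_\lambda$. Outside a discrete subset of $\Omega$, it is algebraically simple and (3.2) holds. For real $\lambda>\lambda_c$, it is the smallest real part in the spectrum. The limit $E_c=E(\lambda_c+)$ is finite and is an eigenvalue of $H_{\lambda_c}$.*

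PROOF. The set of points near which $P(\lambda,E(\lambda))$ vanishes identically is open and closed in $\Omega$, and it contains $\lambda_1$. The corresponding set for $\partial_zP(\lambda,E(\lambda))$ is open and closed, and it omits $\lambda_1$. This proves that $E(\lambda)$ is an eigenvalue, and that it is simple outside a discrete set.

Dropping the cross term shows that the left side of (3.2) is at most $e^{-ru(\lambda)}$ for real $\lambda>\lambda_c$. It is thus holomorphic on $\Omega$, and (3.2) extends by the identity theorem.

Lemma 3.1 gives $|Z_L(\lambda_1)|^{1/L}\to e^{-E(\lambda_1)}$. By (2.9), the same limit formula holds at every real $\lambda>\lambda_c$. For a trace class operator $T$, the number $\limsup|\operatorname{tr}T^n|^{1/n}$ is its spectral radius, as one sees from the power series of $\log\det(1-zT)$. Hence $E(\lambda)$ is the smallest real part in the spectrum.

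By Lidskii's theorem, the trace is the sum of the eigenvalues. Lemma 2.1 therefore shows that $H_{\lambda_c}$ has an eigenvalue. It persists under perturbation, so $E$ is bounded above near $\lambda_c$. The kernel bound shows that $E$ is bounded below there. Since $E$ is convex, it has a finite limit. This limit is an eigenvalue because the set of pairs $(\lambda,z)$ with $z$ in the spectrum is closed. □

Let $\chi$ be an eigenfunction of $H_{\lambda_c}$ for $E_c$. The next lemma is the first of two steps in which positivity determines the local structure of the spectrum.

LEMMA 3.3. *The numbers $(\chi,\chi)$ and $(\chi,Y\chi)$ are not both zero.*

PROOF. Let $\lambda\downarrow\lambda_c$ through points where $E(\lambda)$ is simple. There $\Pi_\lambda=\chi_\lambda\otimes\chi_\lambda/(\chi_\lambda,\chi_\lambda)$, and we may choose $\chi_\lambda$ with norm one and $(\chi_\lambda,\chi_\lambda)>0$. By compactness of the resolvent, a subsequence converges in $L^2$ to a nonzero multiple of $\chi$, which we take to be $\chi$. By (3.2),

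$$\Phi(r):=\int e^{-ry}\chi^2dq\ge0\qquad(r\ge0).$$

By (d), $\Phi$ is entire. It is not identically zero, by uniqueness of Fourier transforms.

With derivatives taken in $y$, we have $\chi''=V\chi$, where $g^2V=\Psi(y)-\lambda_cy+gE_c$. Hence $(\chi^2)'''=4V(\chi^2)'+2V'\chi^2$. Multiply by $y^n$ and integrate by parts. This gives

$$\int\big(y^n\psi(y)+2ny^{n-1}\Psi(y)+P_n(y)\big)\chi^2dq=0,\qquad n\ge0,\tag{3.3}$$

where $P_n$ is a polynomial of degree at most $n$.

Consider the statement

$$(S_n)\qquad\Phi^{(j)}(0)=0\ \text{ for }j\le n+1,\qquad\Phi^{(j)}=0\ \ \nu\text{-a.e. for }j\le n-1 .$$

If the lemma is false, $(S_0)$ holds. Assume $(S_n)$, and insert into (3.3) the formula for $\psi$ together with

$$\Psi(y)=\frac{by^3}3+\int\Big(\frac{1-e^{-ry}}r-y+\frac{ry^2}2\Big)\nu(dr).$$

All but two terms vanish, leaving

$$b\Big(1+\frac{2n}3\Big)\Phi^{(n+2)}(0)+\int\Phi^{(n)}d\nu=0.$$

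Each derivative appearing here is nonnegative, because $\Phi\ge0$ on $[0,\infty)$ and all lower derivatives vanish at the point in question. So both terms are zero.

If $b>0$, this proves $(S_{n+1})$. By induction all derivatives of $\Phi$ vanish at zero. If $b=0$, the case $n=0$ shows that $\Phi$ vanishes on the support of $\nu$, which accumulates at zero by Condition (B). In either case $\Phi\equiv0$, a contradiction. □

3.3. *The resolvent near the critical point.* Write $\varepsilon=\lambda-\lambda_c$.

LEMMA 3.4. *There are an integer $m\ge2$, a number $\theta>0$ and a rank-one projection $Q$ with the following properties. Put $\varepsilon=\eta^m$. Then $E$ extends to a holomorphic function of $\eta$ near zero,*

$$E=E_c-\theta\eta+O(\eta^2),\tag{3.4}$$

*which is a simple eigenvalue for $\eta\ne0$. As $\eta\to0$,*

$$\eta^m\,YR_\lambda(E+\eta z)\longrightarrow\frac{Q}{1-(1-z/\theta)^m}\tag{3.5}$$

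*in operator norm, locally uniformly away from the poles.*

PROOF. Choose $\phi$ with $(\phi,\chi)=1$. Suppose that $(H_{\lambda_c}-E_c)v+(\phi,v)\phi=0$. Pairing with $\chi$ gives $(\phi,v)=0$, and then (d) gives $v=0$. By the Fredholm alternative,

$$\tilde R(\lambda,z)=(H_\lambda+\phi\otimes\phi-z)^{-1}$$

exists near $(\lambda_c,E_c)$. Both $\tilde R$ and $Y\tilde R$ are holomorphic there, and $\tilde R(\lambda_c,E_c)\phi=\chi$. We have

$$R_\lambda(z)=\tilde R+\frac{\tilde R\phi\otimes\tilde R\phi}{d(\lambda,z)},\qquad d=1-(\phi,\tilde R\phi).\tag{3.6}$$

The nearby eigenvalues are the zeros of $d$. At $(\lambda_c,E_c)$ we have $\partial_zd=-(\chi,\chi)$ and $\partial_\lambda d=(\chi,Y\chi)$.

Suppose that $(\chi,\chi)\ne0$. The implicit function theorem then extends $E$, and hence $u'$, holomorphically across $\lambda_c$. This contradicts Landau's theorem: the Laplace transform of a positive measure is singular at its abscissa of convergence [22, Chapter II]. So $(\chi,\chi)=0$, and Lemma 3.3 gives $(\chi,Y\chi)\ne0$.

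The spectrum is discrete, so $d(\lambda_c,\cdot)$ has a zero of finite order $m\ge2$ at $E_c$. Thus, for some $a\ne0$,

$$\frac{d(\lambda_c+\varepsilon,E_c-\zeta)}{(\chi,Y\chi)}=\varepsilon-a\zeta^m+O\big(|\varepsilon|^2+|\varepsilon\zeta|+|\zeta|^{m+1}\big).$$

The $m$ small roots $\zeta$ are holomorphic in $\eta$, and simple for $\eta\ne0$. One of them gives (3.4), with $a\theta^m=1$. Since $E$ is real and convex for $\lambda>\lambda_c$, we have $\theta>0$. Substitution in (3.6) gives (3.5), with $Q=Y\chi\otimes\chi/(\chi,Y\chi)$. □

## 4. Moments of $\ell$.

The purpose of this section is to show that $m=2$ and to find the asymptotics of the moments. For $\mathbf n=(n_1,\dots,n_k)$ with $k\ge1$, put $N=\sum n_j$ and

$$M_{\mathbf n}(\lambda)=\mathbb N\Big(e^{-\lambda\sigma-gI}\prod_{j=1}^k\langle\ell,x^{n_j}\rangle\Big).$$

These integrals converge absolutely on $\Omega$. Indeed, the product is at most $\sigma^kF$ in modulus, where $F=\sigma^{-1}\langle\ell,|x|^N\rangle$. By Jensen's inequality and (2.6), $\mathbb N(\sigma e^{-\sigma}F^p)<\infty$ for every $p\ge1$. Now apply Hölder's inequality for the measure $\sigma e^{-gI}\mathbb N$, with $p$ large.

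4.1. *A trace formula.* For real $\lambda$ near $\lambda_1$, let

$$S(t)=e^{-t(H_\lambda-E(\lambda))},\qquad G(t)=Y\big(S(t)1_{\{t>0\}}-\Pi_\lambda\big).$$

By (c) and Lemma 3.1, $\|G(t)\|\le Kt^{-1/2}e^{-\delta t}$ for $t>0$, after decreasing $\delta$. For $t\le0$, the operator $G(t)$ is constant and has rank one.

LEMMA 4.1. *For these $\lambda$, the measure $\mathbb N(e^{-\lambda\sigma-gI}\ell^{\otimes k})$ has density*

$$g\sum_\tau\operatorname{tr}\big[G(0-x_{\tau(1)})\,G(x_{\tau(1)}-x_{\tau(2)})\cdots G(x_{\tau(k)}-0)\big],\tag{4.1}$$

*where the sum is over the permutations of $\{1,\dots,k\}$.*

PROOF. In (2.8), take $f=\lambda+\sum t_jf_j$ with periodized $f_j\in C_c^\infty(\mathbb R)$, and differentiate once in each $t_j$ at zero. On the circle, the required density is $-g$ times the joint cumulant of $y(x_0)/g,\dots,y(x_k)/g$ under $\gamma_\lambda/Z_L(\lambda)$, where $x_0=0$.

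Let $L\to\infty$. By (b) and Lemma 3.1, the joint moment at points $x_{i_0}>\dots>x_{i_r}$ converges, locally boundedly, to

$$\operatorname{tr}\big[YS(x_{i_0}-x_{i_1})Y\cdots S(x_{i_{r-1}}-x_{i_r})Y\Pi_\lambda\big].$$

Denote this limit by $m_A$, where $A=\{i_0,\dots,i_r\}$. The limiting cumulant is the coefficient of $t_0\cdots t_k$ in $\log(1+\sum_Am_A\prod_{i\in A}t_i)$.

For distinct $x_i$, consider the trace class block operator $\mathcal G=(t_iG(x_i-x_j))_{i,j}$. Its part involving $S$ is strictly triangular, and the rest has rank one. The determinant formula for a rank-one perturbation gives

$$\det(1-\mathcal G)=1+\sum_Am_A\prod_{i\in A}t_i .$$

Now use $\log\det(1-\mathcal G)=-\sum_nn^{-1}\operatorname{tr}\mathcal G^n$ and extract the coefficient. □

LEMMA 4.2. *The function $M_{\mathbf n}$ extends meromorphically in $\eta$ near zero, and*

$$M_{\mathbf n}(\lambda_c+\eta^m)=\eta^{1-m(k+1)-N}\big(A_{\mathbf n}+o(1)\big).$$

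*Here $A_{\mathbf n}$ is the integral of $\prod x_j^{n_j}$ against (4.1), with $G$ replaced by the scalar function*

$$G_*(t)=\frac\theta m\quad(t\le0),\qquad G_*(t)=-\frac\theta m\sum_{j=1}^{m-1}\omega^je^{-\theta(1-\omega^j)t}\quad(t>0),$$

*where $\omega=e^{2\pi i/m}$.*

PROOF. In each term of (4.1), use the increments $t_0,\dots,t_k$ as variables. For $\lambda$ near $\lambda_1$, this writes $M_{\mathbf n}$ as a linear combination, with constant coefficients, of the integrals

$$J_{\mathbf r}=\int_{t_0+\dots+t_k=0}\operatorname{tr}\prod_{j=0}^kt_j^{r_j}G(t_j),\qquad\sum r_j=N.$$

Consider operator-valued functions which are polynomials with finite-rank coefficients on $(-\infty,0]$, and which are integrable against $e^{\delta t/2}dt$. This class is closed under convolution. For a member $F$, the transform $\int e^{zt}F(t)dt$ extends meromorphically to a neighborhood of $z=0$, with residue $F(0)$. The transform of $G$ is $YR_\lambda(E+z)$. Since $J_{\mathbf r}$ is the trace of a convolution evaluated at zero,

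$$J_{\mathbf r}=\operatorname{tr}\operatorname*{Res}_{z=0}\prod_{j=0}^k\partial_z^{r_j}\,YR_\lambda(E(\lambda)+z).\tag{4.2}$$

The right side is holomorphic wherever $E(\lambda)$ is simple. By Lemma 3.2, the resulting formula for $M_{\mathbf n}$ holds on $\Omega$ outside a discrete set. By Lemma 3.4, it extends to a punctured disc in $\eta$.

Replace $z$ by $\eta z$, compute the residue on a fixed small circle, and apply (3.5). The residue in (4.2) has bounded rank, since it is a fixed finite sum of terms containing $\Pi_\lambda$. So convergence in operator norm implies convergence of the trace. Thus $\eta^{m(k+1)+N-1}J_{\mathbf r}$ tends to the same residue formed from the scalar function

$$\frac1{1-(1-z/\theta)^m}=\frac\theta m\sum_{j=0}^{m-1}\frac{\omega^j}{z-\theta(1-\omega^j)}.$$

This is the transform of $G_*$. Reversing the computation which led to (4.2) proves the asymptotic formula. In particular, the singularity at $\eta=0$ is at most a pole. □

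4.2. *The order of the branch point.* This is the second use of positivity.

LEMMA 4.3. *We have $m=2$.*

PROOF. For $\eta>0$, take the image under $x\mapsto\eta x$ of the positive measure $\eta^{2m-1}\mathbb N(e^{-\lambda\sigma-gI}\ell(dx))$. By Lemma 4.2 with $k=1$, its moments converge to those of

$$gG_*(x)G_*(-x)\,dx=-\frac{g\theta^2}{m^2}\sum_{j=1}^{m-1}\omega^je^{-\theta(1-\omega^j)|x|}dx.\tag{4.3}$$

A subsequence therefore converges weakly to a positive measure with these moments. Since (4.3) decays exponentially, both measures have Fourier transforms analytic in a strip, and so they coincide. Thus (4.3) is nonnegative.

Suppose that $m\ge3$. The terms $j=1$ and $j=m-1$ then decay strictly more slowly than any others. Their sum is a nonzero multiple of

$$e^{-\theta(1-\cos(2\pi/m))|x|}\cos\Big(\frac{2\pi}m+\theta|x|\sin\frac{2\pi}m\Big).$$

Hence (4.3) changes sign for large $|x|$, a contradiction. □

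Set $D=2/\theta^2$. Theorem 1.4 follows from Lemmas 3.2, 3.4 and 4.3.

For $m=2$,

$$G_*(t)=e^{-\theta t}\,\frac\theta2e^{-\theta|t|}=e^{-\theta t}\int_0^\infty e^{-s}p_{Ds}(t)\,ds .$$

The factors $e^{-\theta t}$ cancel around each cycle in (4.1). What remains is the moment formula for the occupation measure of a Brownian bridge with variance parameter $D$, whose duration is integrated against $g\,e^{-s}p_{Ds}(0)\,ds$. Let $\beta=k+(N+1)/2$. Brownian scaling gives

$$M_{\mathbf n}(\lambda_c+\varepsilon)=\varepsilon^{-\beta}\Big(\frac{g\,\Gamma(\beta)}{\sqrt{2\pi D}}\;\mathbb E\prod_{j=1}^k\langle\ell^B,x^{n_j}\rangle+o(1)\Big).\tag{4.4}$$

## 5. Large clusters.

It remains to invert the Laplace transform in $\sigma$. The first lemma is a version of the Wiener–Ikehara smoothing argument.

LEMMA 5.1. *Let $\Lambda$ be a signed Radon measure on $[0,\infty)$ whose Laplace transform converges absolutely for $\operatorname{Re}\varepsilon>0$. Suppose that near zero the transform is meromorphic in $\sqrt\varepsilon$ and equals $\varepsilon^{-\beta}(A+o(1))$, with $\beta\ge1$. Suppose also that either $\Lambda\ge0$ or*

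$$|\Lambda|([s,s+1])=O(s^{\beta-1}).\tag{5.1}$$

*Then (5.1) holds in both cases. If $w\to\infty$ and $w/s\to0$, then*

$$\Lambda([s,s+w])=\big(A/\Gamma(\beta)+o(1)\big)ws^{\beta-1}.$$

PROOF. In both cases $\Lambda$ is tempered. Subtract finitely many densities of the form $A_js^{\beta_j-1}/\Gamma(\beta_j)$ so as to remove the principal part of its transform. The Fourier transform of the remainder is a bounded function on some interval $(-\delta,\delta)$.

Choose a Schwartz function $h\ge0$ with integral one, positive on $[-1,1]$, whose Fourier transform is supported in that interval. By the Riemann–Lebesgue lemma,

$$h*\Lambda(s)=\big(A/\Gamma(\beta)+o(1)\big)s^{\beta-1}.$$

If $\Lambda\ge0$, this implies (5.1). By (5.1) and the decay of $h$, the integral of $h*\Lambda$ over $[s,s+w]$ differs from $\Lambda([s,s+w])$ by $O(s^{\beta-1})$. □

5.1. *Proof of Theorem 1.2.* Let

$$\Lambda_{\mathbf n}(ds)=\mathbb M\Big(\prod_j\langle\ell,x^{n_j}\rangle;\ \sigma\in ds\Big).$$

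Its Laplace transform is $M_{\mathbf n}(\lambda_c+\varepsilon)$. When $k=1$ and $n_1$ is even, $\Lambda_{\mathbf n}$ is positive, so Lemma 5.1 applies. In general, (5.1) follows from these cases and the inequality

$$\Big|\prod_j\langle\ell,x^{n_j}\rangle\Big|\le\sigma^{k-1}\big(\sigma^{N/2}\langle\ell,1\rangle+\sigma^{-N/2}\langle\ell,x^{2N}\rangle\big).$$

By Lemma 5.1 and (4.4),

$$\Lambda_{\mathbf n}([s,s+w])=\frac{gw}{\sqrt{2\pi Ds}}\;s^k(Ds)^{N/2}\Big(\mathbb E\prod_j\langle\ell^B,x^{n_j}\rangle+o(1)\Big).$$

Here, as in (4.4), the bridge coming from $G_*$ has variance parameter $D$, and expressing its moments through the standard bridge contributes the factor $D^{N/2}$. That is, with $\ell^B$ standard, the leading constant in (4.4) is to be multiplied by $D^{N/2}$.

The case $k=1$, $n_1=0$ gives (1.4). Since $\sigma/s\to1$ uniformly in the window, division by (1.4) gives the convergence of all joint moments of the $\langle\ell^*,x^n\rangle$.

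These are the moments of the vector formed by $k$ independent samples from $\ell^*$. The corresponding vector for $\ell^B$ has Gaussian tails, so its law is determined by its moments. Hence the sampled vectors converge in law for every $k$. This is equivalent to convergence in law of the random probability measures [1, Section 7].

Finally, $\lambda_c\le0$ by (2.6). If $\lambda_c=0$, then $\mathbb M(\sigma\ge s)\le\mathbb N(\sigma\ge s)\to0$. This contradicts (1.4) with $w=\sqrt s$. □

5.2. *Proof of Theorem 1.3.* Since $\mathbb N(1-e^{-\lambda\sigma})=\lambda^{1/\alpha}$,

$$\mathbb N(\sigma\in dt)=c_\alpha t^{-1-1/\alpha}dt,\qquad c_\alpha=\frac1{\alpha\,\Gamma(1-1/\alpha)}.$$

Realize all conditioned excursions by rescaling a single excursion of size one. Denote its expectation by $\mathbb E$ and its collision local time by $I^{(1)}$. At size $t$, space is dilated by $t^{(\alpha-1)/(2\alpha)}$, and

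$$I=t^\rho I^{(1)},\qquad\rho=\frac{\alpha+3}{2\alpha}>1 .$$

Let $F$ be a continuous function of a probability measure, with values in $[1,2]$. Let $F_s$ be the value of $F(\ell^*)$ at size $s$, and put

$$v_s(t)=\frac{c_\alpha\sqrt{2\pi D}}g\,s^{-1/2-1/\alpha}e^{-\lambda_ct}\,\mathbb E\big[F_s\,e^{-gt^\rho I^{(1)}}\big].$$

Both assertions follow once we show that $v_s(s)\to A:=\mathbb EF(\ell^B)$.

Take $w=s^{1/4}$. For $|t-s|\le3w$, the measures $\ell^*$ at sizes $s$ and $t$ differ by a dilation which tends to the identity. By Theorem 1.2, the average of $v_s$ over $[s+jw,s+(j+1)w]$ tends to $A$ for $j=-1,0,1,2$.

The function $\varphi(\tau)=\log\mathbb E[F_se^{-g\tau I^{(1)}}]$ is convex and decreasing, and $\varphi(0)\le\log2$. The average with $j=2$ shows that $\varphi(t^\rho)\ge-Ks$ for $t\le s+2w$. By convexity, $|\varphi'(t^\rho)|\le Ks^{1-\rho}$ for $t\in[s-w,s+2w]$. On that interval,

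$$(\log v_s)''(t)\ge\rho(\rho-1)t^{\rho-2}\varphi'(t^\rho)\ge-K/s .$$

So $\tilde v_s(t)=v_s(t)e^{K(t-s)^2/s}$ is convex there, and $\tilde v_s/v_s\to1$ uniformly. Convexity gives

$$\frac2w\int_s^{s+w}\tilde v_s-\frac1{2w}\int_s^{s+2w}\tilde v_s\ \le\ v_s(s)\ \le\ \frac1{2w}\int_{s-w}^{s+w}\tilde v_s .$$

Both bounds tend to $A$. □
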